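\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}

\newcommand{\cc}{\mathbb C}
\newcommand{\qq}{\mathbb Q}
\newcommand{\pp}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cM}{\mathcal M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\Gr}{\mathbf{Gr}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Pure spinors and the moduli space of $n$-pointed curves of genus 15}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the moduli space of curves of genus fifteen with $n$ marked points has non-negative Kodaira dimension for $n=4$ and is of general type for $n\geq5$. The pluricanonical forms come from two new models of the general curve of genus fifteen. Its canonical model lies on the Grassmannian $G(3,7)$, and it has a rigid map, given by holomorphic differentials, to the spinor variety of $\mathrm{Spin}_{14}$.

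\medskip
\noindent\textbf{Mathematics Subject Classification (2020)}: 14H10, 14H60, 14E08, 14M17.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\Mbar_{g,n}$ be the moduli space of stable $n$-pointed complex curves of genus $g$. Logan \cite{Lo} proved that, for fixed $g\geq4$, it is of general type once $n$ is large. In the genera where $\Mbar_g$ is uniruled, this raises the problem of finding the number of points at which the Kodaira dimension stops being negative; see \cite{F1,AB,FJP}. Farkas and Verra \cite{FV} recently showed that $\Mbar_{16}$ is uniruled, while $\Mbar_{19}$ is of general type by \cite{F2}.

In genus fifteen the gap is wide. Bruno and Verra \cite{BV} proved that $\Mbar_{15}$ is rationally connected, and Benzo \cite{Be} that $\Mbar_{15,n}$ is uniruled for $n\leq2$. In the other direction, the best published bound known to us is that $\Mbar_{15,n}$ is of general type for $n\geq10$, cf.\ \cite{Lo,F1}. Our main result is the following.

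\begin{theorem}\label{main}
The moduli space $\Mbar_{15,4}$ has non-negative Kodaira dimension. For $n\geq5$, the moduli space $\Mbar_{15,n}$ is of general type.
\end{theorem}

We do not compute the exact Kodaira dimension of $\Mbar_{15,4}$, and we do not treat $n=3$.

Mukai \cite{M1,M2} described the general curves of genus $7$, $8$ and $9$ as linear sections of homogeneous varieties. Theorem \ref{main} rests on two related statements in genus fifteen.

\begin{theorem}\label{grass}
A general curve $X$ of genus $15$ admits an embedding in $G(3,7)\subset\pp^{34}$ on which the hyperplanes cut out the complete canonical series.
\end{theorem}

Thus $X$ carries a rank three bundle with canonical determinant and seven sections, although the usual Brill--Noether number of this problem is $-20$.

Let $\VV$ be a quadratic space of dimension $14$, let $G=\mathrm{Spin}(\VV)$, and let $S$ be a half-spin representation, of dimension $64$. The \emph{pure} spinors form the cone over the spinor variety $\Sigma\subset\pp(S)$. This variety has dimension $21$ and parameterizes one family of maximal isotropic subspaces of $\VV$. A \emph{pure differential} on a nodal curve $X$ is a non-zero element
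$$\phi\in S\otimes H^0(X,\omega_X)$$
all of whose values lie in this cone. There is a $G$-equivariant map $v:\wedge^2S\to\VV$, and we attach to $\phi$ the invariant
$$I(\phi)=\big\langle v(\phi(x_1),\phi(x_2)),\,v(\phi(x_3),\phi(x_4))\big\rangle\in H^0(X,\omega_X)^{\otimes4}.$$

\begin{theorem}\label{spinor}
A general curve of genus $15$ carries a nowhere vanishing pure differential $\phi$ with $I(\phi)\neq0$, all of whose first order deformations on the fixed curve come from the action of $G\times\cc^*$.
\end{theorem}

These differentials define a generically finite cover of $\cM_{15}$. Let $h$ be the hyperplane class on $\pp(S\otimes H^0(\omega_X))$. The Jacobian of the cover has class $26\lambda-4\delta_0-8h$. The invariant $I$ has class $4h+\omega_1+\ldots+\omega_4$, where $\omega_j$ is the cotangent class at $x_j$. In the product of the Jacobian with $I^2$ the class $h$ cancels, and what remains gives a pluricanonical form on $\Mbar_{15,4}$.

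Ramification divisors of non-abelian Brill--Noether covers were used in rank two by Farkas, Jensen and Payne \cite{FJP} and by Farkas \cite{F2}; this is the closest earlier work. That a special determinant raises the expected dimension was observed in rank two by Bertram--Feinberg and Mukai, and studied in higher rank by Osserman \cite{Os}.

In \S1 we attach a rational sextic to a canonical curve of genus $12$ in $G(3,7)$. In \S2 we smooth the union and prove Theorems \ref{grass} and \ref{spinor}. The next two sections show that the Jacobian has no poles: \S3 excludes limits with infinite stabilizer, and \S4 deals with limits having zeros. Theorem \ref{main} is proved in \S5.

\section{A reducible curve on the Grassmannian}

Let $V$ be a vector space of dimension $7$ and $\Gr\subset\pp(\wedge^3V^\vee)$ the Grassmannian of its rank three quotients. We write the universal sequence as
$$0\to M\to V\otimes\OO\to E\to0,$$
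and we use the same letters for pullbacks to curves. For a smooth variety in a projective space of lines $\pp(W)$, let
$$\cA\subset W\otimes\OO(1)$$
be the bundle of affine tangent spaces, twisted by $\OO(1)$. It sits in a sequence $0\to\OO\to\cA\to T\to0$, and $\cA^\vee(1)$ is the bundle of first order jets of $\OO(1)$.

Three general sections $\sigma_1,\sigma_2,\sigma_3\in\wedge^2V$ of $\wedge^2E$ vanish on a smooth Fano threefold $Z(\sigma)$ of index one and degree $22$, cf.\ \cite{M1}. Let $C$ be its intersection with two general hyperplanes. This is a curve of genus $12$ with $\omega_C=\OO_C(1)$ and normal bundle $N_C=(\wedge^2E)^{\oplus3}\oplus\OO(1)^{\oplus2}$.

\begin{lemma}\label{bott}
The following hold on $C$.
\begin{enumerate}
\item For a partition $\mu$ with $\mu_1\leq2$, the map of Schur functors $S_\mu V\to H^0(C,S_\mu E)$ is surjective.
\item The maps $V\to H^0(C,E)$ and $\wedge^2V^\vee\to H^0(C,\wedge^2M^\vee)$ are bijective.
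\item $h^0(\wedge^2E)=18$, $h^0(N_C)=78$, and $\wedge^3V\to H^0(C,\cA^\vee(1))$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
The Koszul resolution of $\OO_C$ has terms $K_i=\wedge^i(E^{\oplus3}\oplus\OO^{\oplus2})(-i)$, for $0\leq i\leq11$. Their summands are bundles $S_\alpha E(-i)$ with $\alpha_1\leq3$ and $|\alpha|\leq i$. By Bott's theorem, the cohomology of $S_\beta E(-i)$ and of $S_\alpha E(-i)\otimes\wedge^2M^\vee$ is governed by the sequences
$$(\beta_1+6-i,\ \beta_2+5-i,\ \beta_3+4-i,\ 3,2,1,0),\qquad(\alpha_1+6-i,\ \alpha_2+5-i,\ \alpha_3+4-i,\ 3,2,0,-1).$$
It vanishes if an entry is repeated. Otherwise it is concentrated in the degree given by the number of inversions.

For a summand of $S_\mu E\otimes K_i$ we have $\beta_1\leq5$, and the degree is a multiple of $4$. If $i=4$, no entry is negative, so the degree is $0$. If $i\geq8$, the first entry is at most $3$, so the degree is $12$. Hence $H^i(S_\mu E\otimes K_i)=0$ for $i>0$, which proves (1).

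For $\mu=(1)$ we also have $H^{i-1}(E\otimes K_i)=0$. Indeed, for $i=1$ the entry $3$ is repeated, and for $i=5$ degree $4$ would require $\beta_2\geq4$, whereas $|\beta|\leq6$. In the second sequence, the second or third entry is repeated whenever $1\leq i\leq5$. For $i\geq6$ the first entry is at most $3$, so the degree is at least $10$, and it is $12$ for $i\geq9$. The degree therefore always exceeds $i$. This proves (2).

Riemann--Roch gives $h^0(\wedge^2E)=11+h^0(E)=18$, so $h^0(N_C)=54+24$. By (1), the space of linear forms vanishing on $C$ has dimension $35-12=23$. The forms $\sigma_k\wedge w$, with $w\in V$, and the two hyperplanes map onto $H^0(N_C^\vee(1))=H^0(E)^{\oplus3}\oplus\cc^2$, which also has dimension $23$. So no non-zero linear form has vanishing first jet along $C$.
\end{proof}

\begin{proposition}\label{sextic}
For $C$ general and $\Gamma\subset C$ a set of four general points, there is a map from $R=\pp^1$ to $\Gr$ passing through $\Gamma$ such that:
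\begin{enumerate}
\item $E|_R\cong\OO(2)^{\oplus3}$ and $M^\vee|_R\cong\OO(2)^{\oplus2}\oplus\OO(1)^{\oplus2}$;
\item the elements of $\wedge^2V\otimes V$ vanishing on $C$ map onto $H^0(R,\wedge^2E\otimes E(-\Gamma))$;
\item for general $x,y\in R$ the space $M_x\cap M_y$ is a line, and these lines span $M_x$ as $y$ varies.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal P$ parameterize the following data: a surjection $V\otimes\OO_R\to\OO(2)^{\oplus3}$ for which $\wedge^2V\to H^0(R,\wedge^2E)$ is onto, four distinct points $\Gamma\subset R$, and three forms $\sigma_k\in\wedge^2V$ vanishing at $\Gamma$. The points impose $12$ independent conditions on $\wedge^2V$, so $\mathcal P$ is irreducible. We will see below that it is non-empty. Its general point satisfies (1), as the surjection given by $V=\langle1,z,z^2\rangle\oplus\langle1,z^2\rangle\oplus\langle1,z^2\rangle$ shows.

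We first check that for a general point of $\mathcal P$ the triple $\sigma$ is general and $\Gamma$ is general on $Z(\sigma)$. By (1) we have $H^1(R,T_{\Gr}(-\Gamma))=0$. Hence $\mathcal P$ dominates the irreducible variety of pairs $(\Gamma,\sigma)$ in which $\Gamma\subset Z(\sigma)$ imposes $12$ conditions on $\wedge^2V$. It suffices to find one such pair with $\sigma$ transverse to the zero section at the four points.

Choose a basis $w_1,\ldots,w_7$ of $V$ and let $\Gamma$ consist of the coordinate points $123$, $145$, $246$, $356$. Then
$$\sigma=\sum_{i=1}^3\alpha_i\,w_i\wedge w_{7-i}+\sum_{i=1}^6\beta_i\,w_i\wedge w_7,\qquad\alpha_i,\beta_i\in\cc^3.$$
In the standard coordinates $h_{il}$ at the point $123$, the derivative of $\sigma$ has components
$$\alpha_ih_{j,7-i}-\alpha_jh_{i,7-j}+\beta_ih_{j7}-\beta_jh_{i7},\qquad(i,j)=(1,2),(2,3),(3,1).$$
It is surjective if the $\alpha_i$ form a basis and $(\beta_1,\beta_2,\beta_3)=(\alpha_3,\alpha_1,\alpha_2)$. The symmetries of the configuration permute the four points transitively, so a general $\sigma$ is transverse at all of them.

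Next we write down tensors vanishing on $Z(\sigma)$. Trivialize $\wedge^7V$ and regard $\wedge^2V\otimes V$ as a space of trilinear forms on $V^\vee$. Let $J_\sigma$ be the span of the tensors $\sigma_k\otimes w$, the alternating tensors $\sigma_k\wedge w$, and the tensors
$$\psi_{abcd}(\xi,\eta;\zeta)=\sigma_a\wedge\sigma_b\wedge\iota_\xi\sigma_c\wedge\iota_\eta\sigma_c\wedge\iota_\zeta\sigma_d.$$
At $x\in Z(\sigma)$ we have $\sigma_k\in M_x\wedge V$, and $\iota_\xi\sigma_k\in M_x$ for $\xi\in E_x^\vee$. Since $\wedge^5M_x=0$, all of $J_\sigma$ vanishes on $Z(\sigma)$. Condition (3) and the surjectivity of $J_\sigma\to H^0(R,\wedge^2E\otimes E(-\Gamma))$ are open on $\mathcal P$. It remains to verify them at one point.

Let $q_1,q_2,q_3$ be coordinates on $\pp^2$, and let $u_1,u_2,u_3$ be a basis of a vector space $F$. Take for $V\subset F\otimes H^0(\OO_{\pp^2}(1))$ the span of
$$e_0=\sum_iq_iu_i\qquad\text{and}\qquad e_{ij}=q_ju_i\quad(i\neq j).$$
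It generates $F\otimes\OO(1)$. The products $e_{1a}\wedge e_{2b}$ give $u_1\wedge u_2$ times every quadratic monomial other than $q_1^2$ and $q_2^2$, and $e_0\wedge e_{21}-e_{31}\wedge e_{23}$ gives $q_1^2\,u_1\wedge u_2$. By symmetry, $\wedge^2V$ maps onto $\wedge^2F\otimes H^0(\OO_{\pp^2}(2))$. For $(i,j,k)$ a cyclic permutation of $(1,2,3)$, put
$$a_k=e_{ij}-e_{ji},\qquad\sigma_k=a_k\wedge e_0+a_i\wedge a_j+e_{ki}\wedge e_{kj}.$$
Then $\sigma_k$ maps to $p\,u_i\wedge u_j$, where $p=q_1^2+q_2^2+q_3^2$. A general conic $R\subset\pp^2$, with $\Gamma=R\cap\{p=0\}$, gives a point of $\mathcal P$.

If $\sum l_jq_j=0$ is the line through general points $x$ and $y$, then $M_x\cap M_y$ is spanned by $e_0+\sum_{i\neq j}(l_j/l_i)e_{ij}$. As the line moves in the pencil through $x$, the functions $1$ and $l_j/l_i$ span a space of dimension $4$. This gives (3).

On $\pp^2$, an element of $J_\sigma$ is $p$ times an element of the $27$-dimensional space
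$$\wedge^2F\otimes F\otimes H^0(\OO_{\pp^2}(1))\cong H^0(R,\wedge^2E\otimes E(-\Gamma)).$$
The $\sigma_k\otimes w$ give $\wedge^2F\otimes V$, and the $\sigma_k\wedge w$ give $\wedge^3F\otimes H^0(\OO_{\pp^2}(1))$. No non-zero linear form $l$ satisfies $F\otimes l\subset V$, so these two subspaces span a space of dimension $21+3$. Consider the three functionals
$$\chi_k(\psi)=\psi(e_0^*,\,e_{ij}^*+e_{ji}^*;\,e_0^*).$$
They depend only on the restriction of $\psi$ to $\pp^2$, because $e_0^*$ and $e_{ij}^*$ lie in the fiber of $E^\vee$ at the $j$-th coordinate point. They vanish on all $\sigma_l\otimes w$ and $\sigma_l\wedge w$. On the other hand,
$$\chi_3(\psi_{1321})=\pm\,\sigma_1\wedge\sigma_3\wedge a_2\wedge e_{23}\wedge a_1=\pm\,e_{12}\wedge e_{13}\wedge a_3\wedge e_0\wedge a_2\wedge e_{23}\wedge a_1\neq0.$$
By cyclic symmetry no $\chi_k$ vanishes on $J_\sigma$. The simultaneous sign changes of $u_i$ and $q_i$ preserve $J_\sigma$ and act on the $\chi_k$ by three different characters. So the $\chi_k$ are independent on $J_\sigma$, and the image of $J_\sigma$ has dimension $24+3=27$.
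\end{proof}

Let $X_0$ be the nodal curve of genus $15$ obtained by gluing $C$ and $R$ along $\Gamma$. It maps to $\Gr$, and we write $L$ for the pullback of $\OO(1)$.

\begin{corollary}\label{coh}
On $X_0$ we have
$$h^0(L)=15,\quad h^1(L)=1,\quad h^0(E)\leq7,\quad h^0(\wedge^2M^\vee)\leq22,\quad h^0(\cA^\vee(1))\leq35.$$
Moreover, $\wedge^3V\to H^0(X_0,L)$ is surjective and $h^0(R,\cA(-\Gamma))=3$.
\end{corollary}

\begin{proof}
Restriction to $C$, together with Lemma \ref{bott} and Proposition \ref{sextic}(1), gives the first four statements and the bound $h^0(\wedge^2E)\leq18+3$. By Lemma \ref{bott}(1) and Proposition \ref{sextic}(2), the map $\wedge^2V\otimes V\to H^0(X_0,\wedge^2E\otimes E)$ is onto. The same then holds for its direct summand $\wedge^3V\to H^0(L)$.

We have $\chi(\wedge^2E\otimes E)=126$ and $h^1(\wedge^2E\otimes E)\geq h^1(L)=1$. The sequence
$$0\to\Omega_{\Gr}(1)\to\wedge^2E\otimes V\to\wedge^2E\otimes E\to0$$
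gives $h^0(X_0,\Omega_{\Gr}(1))\leq147-127=20$. Hence $h^0(\cA^\vee(1))\leq20+15$.

By Lemma \ref{bott}(3), the restriction of $H^0(X_0,\cA^\vee(1))$ to $C$ is now injective, so $H^0(R,\cA^\vee\otimes L(-\Gamma))=0$. As $L$ has degree $6$ on $R$, this group is dual to $H^1(R,\cA(-\Gamma))$. Finally, $\chi(R,\cA(-\Gamma))=42-39=3$.
\end{proof}

\section{Deformation theory of canonical maps to homogeneous varieties}

In this section we smooth $X_0$ and then move the smoothing from $\Gr$ into $\Sigma$.

Fix a smooth subvariety of $\pp(W)$. Let $\pi:\cX\to T$ be a family of nodal curves over a smooth base, and $\cL$ a line bundle with $h^1=1$ on every fiber. Let $\mathcal H\to T$ be the space of nowhere vanishing sections $\phi\in W\otimes H^0(X_t,L_t)$ with values in the cone over the subvariety. The inclusion of $\cA$ in $W\otimes\OO(1)$ induces a map
$$\rho:H^1(X_t,\cA)\to W\otimes H^1(X_t,L_t).$$
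If $L_t$ is the dualizing sheaf, the transpose of $\rho$ is the jet map $W^\vee\to H^0(\cA^\vee(1))$. The next lemma is a semiregularity argument in the sense of Bloch \cite{Bl}.

\begin{lemma}\label{semireg}
If $\rho$ is surjective, then $\dim_\phi\mathcal H\geq\dim T+\chi(\cA)+\dim W$. If $\rho$ is bijective, then $\mathcal H\to T$ is smooth at $\phi$.
\end{lemma}

\begin{proof}
The punctured cone is smooth, so $\mathcal H\to T$ has relative tangent space $H^0(\cA)$ and obstruction space $H^1(\cA)$. The image of an obstruction under $\rho$ is the obstruction to lifting $\phi$ as a section of $W\otimes\cL$. This vanishes, since $\pi_*\cL$ is locally free and commutes with base change. So $\ker\rho$ is an obstruction space, and both statements follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{grass}]
Let $B$ be the versal deformation space of $(C,\Gamma)$, of dimension $37$, and let $T$ be the product of $B$ with a disc with coordinate $t$. Glue the fixed pointed curve $(R,\Gamma)$ to the curves of $B$, and smooth the four nodes by equations $x_iy_i=c_it$, with constants $c_i\neq0$. In the resulting family $\cX\to T$, the copies of $R$ over $t=0$ form a Cartier divisor $\mathcal R$. Put $\cL=\omega_{\cX/T}(-\mathcal R)$.

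Over $t=0$, this bundle is canonical on the component of genus $12$ and has degree $6$ on $R$. So $h^1=1$ on all fibers. Rescaling $c_i$ rescales the gluing of $\cL|_{X_0}$ at the $i$-th node, as in the theory of limit canonical systems \cite{EM}. We may therefore choose the $c_i$ so that $\cL|_{X_0}\cong L$. Then $X_0\to\Gr$ gives a point of $\mathcal H$.

At this point $\rho$ is surjective, because $H^1(X_0,L)=H^1(C,\omega_C)$ and the corresponding map for $C$ is surjective by Lemma \ref{bott}(3). Since $\chi(X_0,\cA)=196-182=14$, Lemma \ref{semireg} gives
$$\dim\mathcal H\geq38+14+35=87.$$
A nearby point of $\mathcal H$ over $t=0$ is determined by a deformation $C'$ of $C$ in $\Gr$, four points on it, an isomorphism $\OO_{C'}(1)\cong\omega_{C'}$, and a section on $R$ with prescribed values at $\Gamma$. By Lemma \ref{bott}(3) and Corollary \ref{coh}, these depend on at most $78+4+1+3=86$ parameters.

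Hence $X_0\to\Gr$ deforms to a map from a smooth curve $X$ with $\OO_X(1)=\omega_X$. The map $\wedge^3V\to H^0(\omega_X)$ is still surjective. So is $\rho$, and $h^1(X,\cA)=h^0(X,\cA^\vee(1))\leq35$ by semicontinuity. Thus $\rho$ is bijective. By Lemma \ref{semireg} the map deforms with every deformation of $X$, and we may take $X$ general.
\end{proof}

We turn to $\Sigma$. Its tautological bundle $\mathcal U$ sits in a sequence $0\to\mathcal U\to\VV\otimes\OO\to\mathcal U^\vee\to0$, so $\mathrm{ch}_2(\mathcal U)=0$. Moreover, $\det\mathcal U^\vee=\OO(2)$ and $T_\Sigma=\wedge^2\mathcal U^\vee$. If $H$ is the hyperplane class, we obtain
\begin{equation}\label{chern}
\mathrm{ch}(\cA_\Sigma)=22+12H+2H^2+\ldots
\end{equation}
The bundle $\cA_\Sigma$ is globally generated by the Lie algebra $\mathfrak g\oplus\cc$ of $G\times\cc^*$, which has dimension $92$. Two subspaces in $\Sigma$ meet in odd dimension. When they meet in a line, this line is spanned by the value of $v$ on their spinors, cf.\ \cite[Ch.~III]{Ch}. Stability of a pure differential always refers to the action of $G$ on $S\otimes H^0(\omega_X)$.

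\begin{lemma}\label{kempf}
Let $\phi$ be a semistable pure differential on an integral curve. Then no non-zero $a\in S^\vee$ vanishes on the affine tangent space to $\Sigma$ at $\phi(x)$ for general $x$.
\end{lemma}

\begin{proof}
Suppose that $a$ does. Take a maximal torus fixing the point $[\phi(x)]$, and let $\mu$ be the weight of $\phi(x)$. The weights of $S$ are of the form $(\pm\frac12,\ldots,\pm\frac12)$. Their scalar products with $\mu$ are $\frac74$ or $\frac34$ on the affine tangent space, and $-\frac14$ or $-\frac54$ outside it. Thus every weight occurring in $a$ has positive scalar product with $\mu$. In particular $a$ is unstable.

By Kempf's theorem \cite{Ke}, the optimal destabilizing one-parameter subgroups of $a$ all have the same parabolic subgroup $P$ and are conjugate under $P$. Every maximal torus of $P$ contains one of them, directed towards the point of the weight polytope of $a$ closest to the origin. Choose this torus to fix $[\phi(x)]$ as well, which is possible since any two parabolic subgroups share a maximal torus. By the first paragraph, $\phi(x)$ has positive weight for the optimal subgroup in it. The subspace of vectors of positive weight depends only on the $P$-conjugacy class, so it contains $\phi(x)$ for all $x$. Then $\phi$ is unstable, a contradiction.
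\end{proof}

\begin{proof}[Proof of Theorem \ref{spinor}]
Let $X\subset\Gr$ be the general curve constructed above. By semicontinuity and \S1, we have $h^0(X,E)\leq7$ and $h^0(X,\wedge^2M^\vee)\leq22$, the map $\wedge^2V^\vee\to H^0(X,\wedge^2M^\vee)$ is injective, and $X$ has property (3) of Proposition \ref{sextic}.

For a rank four bundle $F$ with determinant $\omega_X$, the bundle $\wedge^2F$ has a non-degenerate quadratic form with values in $\omega_X$. By Mumford's theorem \cite{Mu}, the parity of $h^0(\wedge^2F)$ is constant in families. Bundles of given rank and determinant form a connected family, and $F=\OO^{\oplus3}\oplus\omega_X$ gives $h^0=48$. Therefore $h^0(\wedge^2M^\vee)=22$, and there is a skew form $\tau$ on $M|_X$ which does not come from $\wedge^2V^\vee$.

Put $\VV=V\oplus V^\vee$ and consider the isotropic subbundles
$$U^s=\{(m,\xi)\in M\oplus V^\vee\ :\ \xi|_M=s\,\tau(m,\cdot)\},\qquad s\in\cc.$$
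They define maps $X\to\Sigma$, which are conjugate under $G$ for $s\neq0$. For $s=0$ the map factors through $\Gr$, and $\OO_\Sigma(1)$ pulls back to $\omega_X$. The square of this pullback does not depend on $s$, so the same holds for all $s$. Let $\phi$ be a pure differential defining $U=U^1$.

The normal bundle of $\Gr$ in $\Sigma$ is $\wedge^2M^\vee\oplus\wedge^2E$. By Serre duality and semicontinuity in $s$,
\begin{equation}\label{h1}
h^1(X,\phi^*\cA_\Sigma)\leq h^1(\cA_{\Gr})+h^0(\wedge^2M^\vee)+h^0(E)\leq35+22+7=64.
\end{equation}

For general $x,y$ we have $M_x+M_y=V$, so $U_x\cap U_y$ injects into the line $M_x\cap M_y$. Having odd dimension, it is a line. Suppose that $I(\phi)=0$. Then the lines $U_x\cap U_y$ span an isotropic subspace of $\VV$. By property (3) this subspace projects onto $V$, so it is the graph of a skew form $\xi\in\wedge^2V^\vee$. For $m\in M_x\cap M_y$, the forms $\xi(m,\cdot)$ and $\tau(m,\cdot)$ agree on $M_x$. Such vectors $m$ span $M_x$, so $\tau$ is the restriction of $\xi$, contrary to its choice.

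Thus $I(\phi)\neq0$, and $\phi$ is semistable. By Lemma \ref{kempf} the map $\rho$ is surjective, and by \eqref{h1} it is bijective. Hence
$$h^0(X,\phi^*\cA_\Sigma)=12\cdot28-22\cdot14+64=92.$$
By Proposition \ref{stable} below, $\phi$ is stable. Its stabilizer is therefore finite, and $H^0(\phi^*\cA_\Sigma)=\mathfrak g\oplus\cc$.
\end{proof}

\section{Stability of pure differentials}

Here we show that strictly semistable pure differentials occur only in codimension two in moduli. Let $X$ be an integral curve of genus $15$ with at most one node. Let $\tilde X$ be its normalization and $\omega$ the pullback of $\omega_X$, of degree $28$.

\begin{definition}
The curve $X$ is \emph{admissible} if it satisfies the following conditions.
\begin{itemize}
\item[(A)] $\tilde X$ carries no $g^1_7$, $g^2_{11}$, $g^3_{13}$ or $g^4_{14}$.
\item[(B)] There are no line bundles $A_1,A_2,A_3$ on $\tilde X$, with at least $2$, $2$ and $3$ sections respectively, such that $\omega-A_1-A_2-A_3$ is effective.
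\end{itemize}
\end{definition}

\begin{lemma}\label{adm}
There is an open subset $\cM^\circ\subset\Mbar_{15}$ of admissible curves without automorphisms which meets every prime divisor other than $\Delta_1,\ldots,\Delta_7$.
\end{lemma}

\begin{proof}
In genus $15$ the Brill--Noether numbers of the series in (A) are at most $-3$. Curves carrying a series with Brill--Noether number at most $-2$ have codimension at least two \cite{EH}. In genus $14$ the four numbers are negative, so (A) also holds at a general point of $\Delta_0$.

If (A) holds and (B) fails, then $A_1$ and $A_2$ are pencils of degree $8$, and $h^0(\omega-A_1-A_2)\geq3$. Smooth curves with a $g^1_8$ form an irreducible divisor. Its general member has a single such pencil $A$, and $h^0(2A)=3$, cf.\ \cite{AC}. Then $h^0(\omega-2A)=1$, so (B) holds for it.

For a general point of $\Delta_0$ we have $\omega=K_{\tilde X}+x+y$, with $x,y$ general, and $\tilde X$ has finitely many $g^1_8$. The bundle $K_{\tilde X}-A_1-A_2$ has degree $10$, so it has $h^0\leq2$ and $h^1\geq3$. Adding two general points does not change its $h^0$, and (B) holds again.
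\end{proof}

\begin{proposition}\label{stable}
On an admissible curve, every semistable pure differential is stable.
\end{proposition}

\begin{proof}
Let $U_x\subset\VV$ correspond to $\phi(x)$, for $x$ general. Consider a one-parameter subgroup with weights $\pm r_j$ on $\VV$, where $r_1\geq\ldots\geq r_7\geq r_8=0$. Let $N_1\subset\ldots\subset N_7$ be an associated isotropic flag. The lowest weight occurring in $\phi$ is
$$\sum_j(r_j-r_{j+1})\big(\dim(U_x\cap N_j)-j/2\big).$$
By the Hilbert--Mumford criterion, $\phi$ is semistable if and only if $\dim(U_x\cap N)\leq\frac12\dim N$ for all isotropic $N\neq0$. It is stable if and only if these inequalities are strict.

Suppose that $\phi$ is strictly semistable, and choose $N$ of maximal dimension $2j$ giving equality. The subspaces $U_x\cap N$ define a map $\tilde X\to G(j,N)$. The images of $U_x\cap N^\perp$ define a map $\bar\phi$ to the spinor variety of $N^\perp/N$. By the criterion and the maximality of $N$, the map $\bar\phi$ is stable. Let $A$ and $B$ be the pullbacks of $\OO(1)$ under these two maps. The lowest weight component of $\phi$ with respect to $N$ is their Segre product, so $\omega-A-B$ is effective.

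The case $j=3$ is impossible. There $\bar\phi$ is a constant isotropic line in a plane, whose preimage in $N^\perp$ violates semistability.

Let $j=2$. Then $\bar\phi$ is a non-degenerate map to $\pp^3$. By (A) we have $\deg B\geq14$, so $\deg A\leq14$, and the image of $\tilde X$ in the quadric $G(2,4)$ spans at most a $\pp^3$. This span is not contained in $G(2,4)$. Otherwise the planes $U_x\cap N$ would contain a fixed line or lie in a fixed $3$-dimensional subspace, against semistability. So the image lies on a quadric of rank $3$ or $4$ in its span. One of the rulings gives a pencil of degree at most $7$, contradicting (A).

Let $j=1$. By semistability $\tilde X\to\pp(N)$ is not constant, so $h^0(A)\geq2$ and $\deg B\leq20$. By (A) and Riemann--Roch, $h^0(B)\leq8$. Now $\bar\phi$ maps to the spinor tenfold in $\pp^{15}$, and the hyperplanes containing its image form a projective space of dimension at least $7$. This space meets the dual spinor tenfold. We can therefore identify the half-spin representation with $\wedge^0F\oplus\wedge^2F\oplus\wedge^4F$, where $\dim F=5$, in such a way that $\bar\phi=(0,\phi_2,\phi_4)$. Viewing $\wedge^4F$ as $F^\vee$, the equations of the tenfold become
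$$\phi_2\wedge\phi_2=0,\qquad\iota_{\phi_4}\phi_2=0.$$
Given a basis $e_1,\ldots,e_5$ of $F$, the one-parameter subgroup $r=(r_1,\ldots,r_5)$ has weight $\sum_{i\in J}r_i-\frac12\sum_ir_i$ on $e_J$. Let $P\subset\wedge^2F$ be the span of the values of $\phi_2$. We have $\dim P\leq8$.

Assume first that $P^\perp$ contains a decomposable form, say $e_1^*\wedge e_2^*$. The component of $\phi_2$ in $\langle e_1,e_2\rangle\otimes\langle e_3,e_4,e_5\rangle$ then has rank at most one. If it always lies in $e_1\otimes\langle e_3,e_4,e_5\rangle$, all weights of $\bar\phi$ for $r=(1,-1,1,1,1)$ are positive. If it always lies in $\langle e_1,e_2\rangle\otimes\langle e_3,e_4\rangle$, all weights for $r=(0,0,1,1,0)$ are non-negative. Stability excludes both, for every such choice of basis. So this component defines a map to $\pp^1\times\pp^2$ whose two projections are non-degenerate. Together with $A$, this contradicts (B).

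Hence $\pp(P^\perp)$ misses the dual Grassmannian, which has codimension $3$. It follows that $\dim P$ is $7$ or $8$, and that $D=G(2,F)\cap\pp(P)$ is a smooth quintic del Pezzo surface or threefold. On the surface, the hyperplane class is the sum of a pencil of conics and a net of twisted cubics. The curve $\phi_2(\tilde X)$ is non-degenerate, so this again contradicts (B).

Finally, let $\dim P=8$. Then $\phi_4$ is a linear function of $\phi_2$. If $\mathcal S$ is the tautological rank two bundle, the equation $\iota_{\phi_4}\phi_2=0$ says that a section $s$ of $\mathcal S^\vee(1)$ on $D$ vanishes along the curve.

If $s=0$, then $\phi_4$ is a section of $\mathcal S^\perp(1)$ on $D$. It extends to $G(2,F)$ by the Koszul complex, since $\mathcal S^\perp$, $\mathcal S^\perp(-1)$ and $\mathcal S^\perp(-2)$ have no cohomology there. Thus $\phi_4=b\wedge\phi_2$ for a constant $b\in\wedge^2F$. But then $\exp(-b)\bar\phi=(0,\phi_2,0)$ is unstable.

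So $s\neq0$. As $\mathrm{Pic}(D)$ is generated by $\OO(1)$ and $H^0(D,\mathcal S^\vee(-1))=0$, the divisorial part of the zero locus of $s$ is at most a hyperplane section. Our non-degenerate curve is therefore a component of the codimension two zero locus of a section of $\mathcal S^\vee(1)$ or of $\mathcal S^\vee$. These loci have degree $12$ and $2$. So the curve has degree $e$ with $7\leq e\leq12$, and $\tilde X$ covers it with a degree $k$ satisfying $ke\leq20$. Projection from five general points of the curve gives a net of degree at most $k(e-5)\leq10$. This contradicts (A).
\end{proof}

\section{Zeros of pure differentials and the ramification class}

We now compute the class of the Jacobian. A limit of pure differentials may have zeros, and the first task is to determine the sign of their contribution. From now on $\cA=\cA_\Sigma$.

Let $\cX\to T=\mathrm{Spec}\,\cc[[t]]$ be a family of nodal curves with smooth generic fiber. Let $\phi$ be a section of $S\otimes\cL$ with pure values, vanishing only at finitely many closed points. Away from them $\phi^*\cA$ is a subbundle of $S\otimes\cL$, and we denote by $\cA_\phi\subset S\otimes\cL$ the saturated subsheaf extending it.

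After a base change, there is a birational morphism $\beta:\tilde\cX\to\cX$ from a family of nodal curves on which $\phi$ defines a morphism $\tilde\phi$ to $\Sigma$. Write
$$\tilde\phi^*\OO(1)=\beta^*\cL(-Z),\qquad\omega_{\tilde\cX/T}=\beta^*\omega_{\cX/T}(K),$$
with $Z$ and $K$ exceptional. Since $\cA$ is globally generated, $R^1\beta_*\tilde\phi^*\cA=0$. For a zero $p$ of $\phi$, let $Z_p$ be the part of $Z$ over $p$, and put
$$\eps_p=\mathrm{length}_p\big(\cA_\phi/\beta_*\tilde\phi^*\cA\big)+2Z_p^2+6Z_p\cdot K.$$
The surfaces involved have rational singularities, so $\eps_p$ does not depend on $\beta$. A base change multiplies it by its degree. It depends only on the formal germ of $\phi$ at $p$, up to the action of $(G\times\cc^*)(\hat\OO_p)$.

\begin{lemma}\label{local}
We have $\eps_p\geq0$.
\end{lemma}

The proof reduces to genus zero by a division argument of the kind used by Drinfeld \cite{Dr}. For related results on canonical classes of spaces of quasi-maps, see \cite{BF}.

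\begin{proof}
Choose a family $\mathcal Q\to T$ of curves of type $(1,1)$ in $\pp^1\times\pp^1$ having a point $p$ with the same complete local ring. If $p$ is a smooth point, we take $\mathcal Q$ constant and smooth. For a general decomposition $\VV=V\oplus V^\vee$ we have $S=\wedge^{\mathrm{even}}V$ and
$$\phi=f\exp(b/f)=\Big(f,\ b,\ \frac{b^2}{2f},\ \frac{b^3}{6f^2}\Big),\qquad f\in\hat\OO_p,\quad b\in\wedge^2V\otimes\hat\OO_p,$$
where $f$ vanishes on no branch of the special fiber. The ring $\hat\OO_p/(f^2)$ is finite over $\cc[[t]]$, so it defines a closed subscheme of $\mathcal Q$.

Take a sufficiently ample line bundle on $\mathcal Q$, trivialized near $p$, and general sections $f'$ and $b'$ congruent to $f$ and $b$ modulo $f^2$. Then $f'/f$ is a unit and $b'/f'-b/f$ is regular at $p$. So $\phi'=f'\exp(b'/f')$ has the same $\eps_p$ as $\phi$. Let $D'$ be the part of the divisor of $f'$ disjoint from $p$. By generality $b'^3$ does not vanish on $D'$. After twisting by $2D'$, the section $\phi'$ is regular and vanishes only at $p$. We may thus assume that $\cX=\mathcal Q$, that $\cL=\OO(d_1,d_2)$ with $d_i>0$, and that $p$ is the only zero. Put $d=d_1+d_2$.

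Consider the pairs consisting of a curve of type $(1,1)$ and a section of $S\otimes\OO(d_1,d_2)$ on it, with pure values and finitely many zeros. Since $\Sigma$ is convex, the pairs without zeros form a smooth variety $Q^\circ$ of dimension $3+12d+22$. Each zero at a smooth point lowers the dimension by $11$. The pairs with a zero at a node depend on at most $2+12(d-2)+2\cdot22=12d+22$ parameters. Hence, if $Q$ is the normalization of the closure of $Q^\circ$ among all pairs, the complement of $Q^\circ$ in $Q$ has codimension at least $3$.

The stack of genus zero stable maps to $\Sigma\times\pp^1\times\pp^1$ of degree $(d,1,1)$ is smooth and proper \cite{FuP}. By \eqref{chern} and Grothendieck--Riemann--Roch, for some $m>0$ it carries an isomorphism of line bundles
$$\Theta:\mathcal N(\OO_\Sigma(1))^{\otimes m}\overset{\sim}{\longrightarrow}(\det\pi_*\cA)^{\otimes m},\qquad\text{where}\quad\mathcal N(\cL)=\langle\cL,\cL\rangle^{\otimes2}\otimes\langle\cL,\omega_\pi\rangle^{\otimes-6}.$$
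Here the brackets denote the Deligne pairing \cite{De}. Pull $\Theta$ back to $Q^\circ$ and compose it with the map induced by $\pi_*\cA\subset S\otimes\pi_*\cL$. We get a homomorphism
$$\theta:\mathcal N(\cL)^{\otimes m}\to\big(\wedge^{12d+22}(S\otimes\pi_*\cL)\big)^{\otimes m}.$$
Both sides are vector bundles on all of $Q$, so $\theta$ extends to $Q$ by normality.

Our section defines a map $T\to Q$. Take for $\tilde\cX$ the corresponding family of stable maps, over which $\Theta$ is an isomorphism. Let $0$ be the closed point of $T$ and $\ell$ the length appearing in $\eps_p$. The identifications on the generic fiber extend to
$$\mathcal N(\tilde\phi^*\OO(1))=\mathcal N(\cL)\big((2Z^2+6Z\cdot K)[0]\big),\qquad\det\pi_*\cA_\phi=(\det\tilde\pi_*\tilde\phi^*\cA)(\ell[0]).$$
The second uses $R^1\tilde\pi_*\tilde\phi^*\cA=0$. As $\pi_*\cA_\phi$ is saturated in $S\otimes\pi_*\cL$, the order of $\theta|_T$ at $0$ is $m\eps_p$. It is non-negative because $\theta$ is regular.
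\end{proof}

Let $\mathbb E$ be the Hodge bundle on $\cM^\circ$. In the proof of Theorem \ref{spinor} we found a nowhere vanishing pure differential with $I(\phi)\neq0$ and $\rho$ bijective. By Lemma \ref{semireg}, the locus of semistable pure differentials in $\pp(S\otimes\mathbb E)$ has an irreducible component dominating $\cM^\circ$ whose general point has these three properties. Its relative dimension is $91=\dim G$.

Let $Y$ be the normalization of this component, and put $h=c_1(\OO_Y(1))$. By Proposition \ref{stable} all points of $Y$ are stable. Hence the quotient $Y/G\to\cM^\circ$ is projective, surjective and generically finite.

\begin{proposition}\label{ram}
A positive multiple of $26\lambda-4\delta_0-8h$ has a non-zero $G$-invariant section on $Y$.
\end{proposition}

\begin{proof}
Let $\pi:\cX\to Y$ be the family of curves, $\cL=\omega_\pi\otimes\OO_Y(1)$, and $\phi$ the tautological section of $S\otimes\cL$. It has finitely many zeros on each fiber and none on the general one. Define $\cA_\phi\subset S\otimes\cL$ as before. We compute $c_1(R\pi_*\cA_\phi)$ in two ways in the class group of $Y$ with rational coefficients. Subsets of codimension two in $Y$ may be ignored.

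On a finite cover of $Y$, the section $\phi$ extends to a family of stable maps. Apply Grothendieck--Riemann--Roch to this family, using \eqref{chern}, and push forward to $Y$. This gives
$$c_1(R\pi_*\cA_\phi)=22\lambda+2\pi_*(\cL^2)-6\pi_*(\cL\cdot\omega_\pi)+D_1.$$
The divisor $D_1$ is supported on the locus where $\phi$ has zeros. Its coefficients are positive multiples of the sums $\sum_p\eps_p$ taken over general transversal arcs, so $D_1\geq0$ by Lemma \ref{local}. With $\kappa=12\lambda-\delta_0$, we have $\pi_*(\cL^2)=\kappa+56h$ and $\pi_*(\cL\cdot\omega_\pi)=\kappa+28h$. Therefore
\begin{equation}\label{first}
c_1(R\pi_*\cA_\phi)=-26\lambda+4\delta_0-56h+D_1.
\end{equation}

The stabilizers are finite, so the action on $\phi$ embeds $(\mathfrak g\oplus\cc)\otimes\OO_Y$ as a subbundle of $S\otimes\pi_*\cL$. It is contained in $\pi_*\cA_\phi$, which also has rank $92$. Thus $\pi_*\cA_\phi$ is trivial.

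The map
$$R^1\pi_*\cA_\phi\to S\otimes R^1\pi_*\cL=S\otimes\OO_Y(1)$$
is generically bijective. It is also surjective at every point. Indeed, by Serre duality, a linear form killing its image on a fiber vanishes on the affine tangent spaces along the curve, and Lemma \ref{kempf} excludes this. The kernel is a torsion sheaf, whose class is an effective divisor $D_2$. Hence
\begin{equation}\label{second}
c_1(R\pi_*\cA_\phi)=-64h-D_2.
\end{equation}

Comparing \eqref{first} and \eqref{second}, we find $26\lambda-4\delta_0-8h=D_1+D_2$. The right hand side is effective, and its components are $G$-invariant because $G$ is connected. A section defining a multiple of it is invariant, since $G$ has no characters.
\end{proof}

\section{The Kodaira dimension of $\Mbar_{15,n}$}

Let $\omega_j$ be the pullback to $\Mbar_{15,n}$ of the cotangent class on $\Mbar_{15,1}$, under the map remembering the $j$-th point. Let $\delta_{i:J}$ be the class of the boundary divisor $\Delta_{i:J}$, whose component of genus $i$ carries the points labelled by $J$. We write
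$$K_{15}=13\lambda-2\delta_0-3\delta_1-2\delta_2-\ldots-2\delta_7$$
for the canonical class of $\Mbar_{15}$ and for its pullbacks.

\begin{proposition}\label{eff}
The class $K_{15}+\omega_1+\ldots+\omega_4$ is represented by an effective $\qq$-divisor on $\Mbar_{15,4}$.
\end{proposition}

\begin{proof}
Let $\mathcal C^4$ be the fourth fiber power of the universal curve over $\cM^\circ$. On $Y\times_{\cM^\circ}\mathcal C^4$, the invariant $I$ is a non-zero section of $4h+\sum\omega_j$. Let $s$ be an invariant section of $m(26\lambda-4\delta_0-8h)$, as in Proposition \ref{ram}. Then $sI^{2m}$ is a non-zero invariant section of
$$2m\big(13\lambda-2\delta_0+\omega_1+\ldots+\omega_4\big).$$
This line bundle comes from $\mathcal C^4$, so the section descends to $(Y/G)\times_{\cM^\circ}\mathcal C^4$. Outside codimension two, $Y/G$ is finite and flat over $\cM^\circ$, and we can take the norm down to $\mathcal C^4$. Pulling back to $\Mbar_{15,4}$ and taking the closure, we obtain an effective $\qq$-divisor
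$$D\equiv13\lambda-2\delta_0+\sum_{j=1}^4\omega_j-\sum_{i=1}^7\sum_Jb_{i:J}\,\delta_{i:J}$$
containing no $\Delta_{i:J}$ with $1\leq i\leq7$. It remains to show that $b_{i:J}\geq3$. We use pencils, as in \cite{FP}.

A general curve of genus $i\leq7$ moves in the very ample linear system of the table below, which has dimension at least $7$. Five general points of the curve are base points of a general pencil in it. The singular members of this pencil have one node. They are irreducible, because very ample divisors are $2$-connected except on scrolls and on the Veronese surface \cite{VdV}. The last two rows give the degree $l_i$ of $\lambda$ and the number $d_i$ of singular members.
$$\begin{array}{c|ccccccc}
i&1&2&3&4&5&6&7\\\hline
\text{surface}&\pp^2&\pp^1\times\pp^1&\pp^2&\pp^1\times\pp^1&\mathrm{dP}_4&\mathrm{dP}_5&K3\\
\text{system}&\OO(3)&\OO(2,3)&\OO(4)&\OO(3,3)&-2K&-2K&\OO(1)\\
l_i&1&2&3&4&5&6&8\\
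d_i&12&20&27&34&40&47&60
\end{array}$$
Here $\mathrm{dP}_e$ is a del Pezzo surface of degree $e$.

Mark $|J|$ base points. Along another one, attach a fixed general curve of genus $15-i$ carrying the remaining marked points. The resulting curves sweep out $\Delta_{i:J}$, so they meet $D$ non-negatively. On such a curve $\delta_{i:J}$ has degree $-1$, each $\omega_j$ with $j\in J$ has degree $1$, and the classes $\lambda$ and $\delta_0$ have degrees $l_i$ and $d_i$. All other classes in the expression for $D$ have degree $0$. Hence
$$b_{i:J}\geq2d_i-13l_i-4\geq7.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \cite[\S2]{Lo}, for $g\geq4$ the pluricanonical forms on the smooth locus of $\Mbar_{g,n}$ extend to any resolution, and
$$K_{\Mbar_{g,n}}=13\lambda+\sum_j\psi_j-2\delta-\delta_{1:\emptyset},$$
where $\delta$ is the total boundary. Since $\psi_j=\omega_j+\sum_{J\ni j}\delta_{0:J}$, we can write
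$$K_{\Mbar_{15,n}}=K_{15}+\sum_{j=1}^n\omega_j+\sum_{|J|\geq2}(|J|-2)\,\delta_{0:J}+\sum_{J\neq\emptyset}\delta_{1:J}.$$
For $n\geq4$, pull back the divisor of Proposition \ref{eff} under all forgetful maps to $\Mbar_{15,4}$ and take the average. This shows that
$$K_{\Mbar_{15,n}}-\frac{n-4}{n}\,(\omega_1+\ldots+\omega_n)$$
is represented by an effective $\qq$-divisor. For $n=4$, this says that the Kodaira dimension is non-negative.

Each $\omega_j$ is the pullback of a big and nef class on $\Mbar_{15,1}$, and their sum is big on the general fiber of $\Mbar_{15,n}\to\Mbar_{15,1}$. So the sum is big. For $n\geq5$ the canonical class is therefore big, and $\Mbar_{15,n}$ is of general type.
\end{proof}

\end{document}
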